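\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\G{\mathcal{G}}
\newcommand\TT{\mathcal{T}}
\newcommand\RR{\mathcal{R}}
\newcommand\K{\mathcal{K}}
\newcommand\CC{\mathcal{C}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Symplectic non-squeezing for Benjamin--Ono]{Symplectic non-squeezing for the Benjamin--Ono flow on the line and the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove symplectic non-squeezing for smooth solutions of the Benjamin--Ono equation on $\R$ and on $\T$. The phase space $\dot H^{-1/2}$ is scaling-critical, and we show that the image of a ball lies in no cylinder of finite radius. On the line, every smooth solution is a local smooth limit, for $t\ne0$, of solutions whose data converge to any prescribed point of $\dot H^{-1/2}$. On the circle, the image of every ball is dense in $H^{-s}$ for $s>\frac12$, among functions of mean zero. The proofs rely on homogenization for the Lax operator.
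\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Benjamin--Ono equation
\begin{equation}\label{BO}\tag{BO}
\partial_tu=\partial_x\big(|D|u-u^2\big),\qquad D=-i\partial_x .
\end{equation}
Here $u$ is real and $x\in X$, where $X$ is the line $\R$ or the circle $\T=\R/2\pi\Z$. The equation goes back to Benjamin \cite{Ben} and Ono \cite{Ono}, who used it to model long internal waves in deep water. It is Hamiltonian and completely integrable. The Hamiltonian and the symplectic form are
\[
H(u)=\int \tfrac12u|D|u-\tfrac13u^3\,dx,\qquad \omega(u,v)=\int u\,\partial_x^{-1}v\,dx,
\]
so the symplectic Hilbert space of \eqref{BO} is the real space $\dot H^{-1/2}(X)$.

In finite dimensions, a Hamiltonian flow obeys the following constraint.

\begin{theorem}[Gromov \cite{Gr}]
Let $l\in\C^n$ be a unit vector, $\alpha\in\C$, and $0<r<R$. No symplectic embedding sends a ball of radius $R$ in $\C^n$ into the cylinder $\{\zeta:|\la l,\zeta\ra-\alpha|\le r\}$.
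\end{theorem}

For \eqref{BO} the corresponding question meets an immediate obstacle. The space $\dot H^{-1/2}$ is critical for the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$, and there is no continuous flow on its balls. We therefore ask for a \emph{smooth} solution that starts in the ball and misses the cylinder. This is the more demanding formulation, and it needs no notion of rough solution.

Let $\Phi_t$ be the flow of \eqref{BO} on smooth data. Let $\CC$ be the space of real functions in $C_c^\infty(X)$, and $\CC_0$ the subspace of those with integral zero. It is dense in $\dot H^{-1/2}(X)$.

\begin{theorem}\label{sns}
Let $X=\R$ or $\T$. Let $z\in\dot H^{-1/2}(X)$, let $l\in\dot H^{1/2}(X;\C)$ be nonzero, and let $\alpha\in\C$, $T\ne0$, and $r,R\in(0,\infty)$. Then there is $u_0\in\CC_0$ such that
\[
\|u_0-z\|_{\dot H^{-1/2}}<R\qquad\text{and}\qquad|\la l,\Phi_Tu_0\ra-\alpha|>r .
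\]
\end{theorem}

The analogue of Gromov's theorem is the case $\|l\|_{\dot H^{1/2}}=1$, $r<R$. We need no relation between $r$ and $R$.

Non-squeezing for Hamiltonian PDE was first studied by Kuksin \cite{Ku}, who treated compact perturbations of linear flows. His theorem covers, for example, the BBM equation \cite{Rou}. Bourgain \cite{Bou} proved non-squeezing for the cubic NLS on the circle, and Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT} proved it for KdV on the circle. Mendelson \cite{M} considered the cubic Klein--Gordon equation on $\T^3$, whose symplectic space is critical. In infinite volume, Killip, Vi\c san, and Zhang \cite{KVZ1,KVZ2} treated the cubic NLS on $\R$ and $\R^2$, and Ntekoume \cite{Nt} treated KdV on $\R$.

All of these results use a well-posedness theory in the symplectic space, together with a reduction to finite dimensions. Some information about the equation is indispensable: Abbondandolo \cite{Ab} recently showed that non-squeezing fails for general symplectomorphisms of Hilbert space. We know of no earlier non-squeezing theorem for \eqref{BO}.

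The equation is well-posed in $H^s$ for $s>-\frac12$. This was proved on the circle by G\'erard, Kappeler, and Topalov \cite{GKT}, and in both geometries by Killip, Laurens, and Vi\c san \cite{KLV}. On the circle, G\'erard and Topalov \cite{GT} reached the space $H^{-1/2,\sqrt{\log}}$. Ill-posedness for $s<-\frac12$ was shown in \cite{BL,AH}.

The result closest to ours is \cite[Theorem 2]{GKT}. It gives smooth periodic data tending to zero in $H^{-1/2}$ for which the first Fourier coefficient of the solution does not tend to zero pointwise on any time interval. That theorem does not identify any limit, does not apply at a prescribed time, and concerns neighborhoods of constants only. We are not aware of a counterpart on the line.

Theorem \ref{sns} comes from two much stronger statements. They say that knowing the datum to arbitrary precision in the symplectic norm gives no local information about the solution at any other time.

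\begin{theorem}\label{line}
Let $z\in\dot H^{-1/2}(\R)$ and let $y\in H^\infty(\R)$ be real. There are $u_n\in\CC_0$ such that $u_n\to z$ in $\dot H^{-1/2}(\R)$ and
\[
(\Phi_tu_n)(x)\to(\Phi_ty)(x)
\]
uniformly, with all derivatives, on compact subsets of $\{(t,x):t\ne0\}$.
\end{theorem}

\begin{theorem}\label{circle}
Let $z,w\in\dot H^{-1/2}(\T)$, $T\ne0$, $s>\frac12$, $k_0\geq1$, and $\varepsilon>0$. There is $u_0\in\CC_0$ such that
\[
\|u_0-z\|_{\dot H^{-1/2}}<\varepsilon,\qquad\|\Phi_Tu_0-w\|_{H^{-s}}<\varepsilon,\qquad
\widehat{\Phi_Tu_0}(k)=\hat w(k)\quad\text{for }|k|\le k_0 .
\]
\end{theorem}

In particular, the image of any ball projects \emph{onto} the span of any finite set of nonzero Fourier modes. We do not know whether $s=\frac12$ is allowed in Theorem \ref{circle}.

Let us describe the proofs. The Lax operator of \eqref{BO} has a Green's function with a logarithmic singularity. A spike of width $1/N$ and mass close to a critical multiple of $1/\log N$ is therefore resonant, although it is small in $H^{-1/2}$. This is the mechanism by which point interactions arise in two dimensions \cite{AGHH}, and the example in \cite{GKT} consists of one concentrating spike. In Section \ref{sec:hom} we tune a fine array of spikes so that it acts on the resolvent like an arbitrary prescribed potential. For Schr\"odinger operators, homogenization of point interactions is due to Figari, Holden, and Teta \cite{FHT}; see also \cite{CCF}. We need a version with smooth potentials, limits of either sign, and convergence of the scattering operator, and we prove it directly.

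We pass from resolvents to solutions with G\'erard's explicit formulas \cite{G}. On the line (Section \ref{sec:line}) the high frequencies escape. On the circle (Section \ref{sec:circle}) they return, and at times in $\pi\mathbb Q$ they leave a trace in the limit. We compute this trace to leading order, in the spirit of microlocal defect measures \cite{G91}, and cancel it by inserting the spikes in many small steps.

Theorem \ref{sns} is proved in Section \ref{sec:sns}. On the line we use a technique employed for KdV in \cite{Nt}: the functional $\la l,u(T)\ra$ is passed to a weak $H^{-1}$ limit, which is identified through the Lax resolvent. Gromov's theorem is not used. Section \ref{sec:sharp} shows that on the circle our results hold right up to the space of \cite{GT}.

\section{Preliminaries}

In both geometries we put $dm=dx/2\pi$ and
\[
[f]=\int f\,dm,\qquad\la f,g\ra=\int f\bar g\,dm,\qquad\hat f(\xi)=\int e^{-i\xi x}f\,dm .
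\]
Then $\la f,g\ra=\int\hat f\,\overline{\hat g}\,d\xi$, where $d\xi$ is counting measure on $\Z$ if $X=\T$. The norms of $H^s$ and $\dot H^s$ have the weights $\la\xi\ra^{s}$ and $|\xi|^{s}$, and $H^\infty=\bigcap_sH^s$. Elements of $\dot H^{-1/2}(\T)$ have mean zero, and elements of $\dot H^{1/2}$ are defined modulo constants. The two spaces are paired on the Fourier side. Data and potentials are always real.

The flow is jointly continuous on $\R\times H^\infty$ \cite{ABFS}. It commutes with translations and conserves the $L^2$ norm, and on $\T$ it conserves the mean. On $\R$, Duhamel's formula gives $|\widehat{\Phi_tu_0}(\xi)|\le|\hat u_0(\xi)|+|t\xi|\|u_0\|_{L^2}^2$. Thus $\Phi_t\CC_0\subset\dot H^{-1/2}$ in both geometries. On $\T$ we have the Galilean symmetry
\begin{equation}\label{gal}
\Phi_t(u_0+b)=b+(\Phi_tu_0)(\cdot-2bt),\qquad b\in\R .
\end{equation}

\subsection{The Lax operator}
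Let $\Pi$ be the projection onto frequencies $\xi\ge0$, and let $L^2_+=\Pi L^2$ and $H^s_+=\Pi H^s$. For bounded $u$, the operator
\[
L_uf=Df-\Pi(uf)
\]
is self-adjoint on $L^2_+$, with domain $H^1_+$ and form domain $H^{1/2}_+$. If $u(t)=\Phi_tu_0$ with $u_0\in H^\infty$, there are unitary operators $\mathcal U(t)$ with
\begin{equation}\label{lax}
\mathcal U(t)^*L_{u(t)}\,\mathcal U(t)=L_{u_0},\qquad \mathcal U(t)^*\Pi u(t)=e^{itL_{u_0}^2}\Pi u_0 ;
\end{equation}
see \cite[Sections 2 and 3]{G}. On $\T$, the operator $L_u$ has compact resolvent and simple eigenvalues $\lambda_0(u)<\lambda_1(u)<\cdots$. By \cite[Propositions 2.2 and 3.1]{GK},
\begin{equation}\label{eig}
\lambda_j(u)-j\ \text{ is nondecreasing in $j$ and tends to }-[u].
\end{equation}

The next bound uses the conserved quantity $\beta$ of \cite{KLV}.

\begin{lemma}\label{apriori}
Let $s>\frac12$ and $\kappa\ge1$, and let $u_0\in H^\infty$ satisfy $L_{u_0}+\kappa\ge1$. Put $\beta=\la(L_{u_0}+\kappa)^{-1}\Pi u_0,\Pi u_0\ra$. Then
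\[
\sup_t\|\Phi_tu_0\|_{H^{-s}}\le C(s,\kappa)(1+\beta).
\]
On $\T$ we have $\beta\le\kappa^2-[u_0]$.
\end{lemma}

\begin{proof}
Let $u=\Phi_tu_0$. By \eqref{lax}, $L_u+\kappa\ge1$ and $\beta$ is conserved. Since $H^s$ is an algebra, Cauchy--Schwarz gives
\[
|\la\Pi u,g\ra|^2\le\beta\la(L_u+\kappa)g,g\ra\lesssim\beta\,(1+\|u\|_{H^{-s}})\|g\|_{H^s}^2,\qquad g\in H^\infty_+ .
\]
As $u$ is real, $\|u\|_{H^{-s}}^2\lesssim\beta(1+\|u\|_{H^{-s}})$, which proves the first claim. For the second, use $\Pi u_0=-L_{u_0}1$ and the inequality $\lambda^2/(\lambda+\kappa)\le\lambda+\kappa^2$, valid for $\lambda+\kappa\ge1$.
\end{proof}

\subsection{The explicit formulas}
Let $S$ be multiplication by $e^{ix}$ on $L^2_+(\T)$. We state G\'erard's formulas in our normalization.

\begin{theorem}[G\'erard \cite{G}]\label{explicit}
Let $u_0\in H^\infty$.
\begin{enumerate}
\item On $\T$, for $k\ge0$ we have
$\widehat{\Phi_tu_0}(k)=\big\la\Pi u_0,\big(Se^{-it(1+2L_{u_0})}\big)^k1\big\ra$.
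\item On $\R$, for $t\ne0$ and $\im\zeta>0$ there is a unique $f\in L^2_+$ with
\[
(i\partial_\xi-2t\xi-\zeta)\hat f=-2t\,\widehat{u_0(1+f)}\quad\text{on }(0,\infty).
\]
The holomorphic extension of $\Pi\Phi_tu_0$ takes the value $\frac i{2t}\hat f(0^+)$ at $\zeta$.
\end{enumerate}
\end{theorem}

The function $f$ in (2) is $-2t$ times the one that appears in \cite{G}.

\section{From point interactions to potentials}\label{sec:hom}

In this section $X$ is either $\R$ or $\T$. For $\kappa\ge1$, let $\G$ be the Fourier multiplier $1_{\xi\ge0}/(\xi+\kappa)$. It maps $H^s$ to $H^{s+1}$. Whenever $1-u\G$ is invertible on $L^2$, we define
\[
\TT(u)=(1-u\G)^{-1}u,\qquad\RR(u)=\G(1-u\G)^{-1}.
\]
Since $(L_u+\kappa)\G=\Pi(1-u\G)$, we then have
\begin{equation}\label{TR}
\RR(u)=(L_u+\kappa)^{-1}\Pi=\G+\G\TT(u)\G,\qquad\TT(u)=u+u\RR(u)u .
\end{equation}

\subsection{The array of spikes}
Fix $\phi\in C_c^\infty((-1,1))$ with $\phi\ge0$ and $[\phi]=1$. Let $V\in\CC$. For large $n$, choose any $\ell=\ell_n\ge n^3$ and put
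\[
N=e^\ell,\qquad x_j=\frac{2\pi j}n,\qquad a_j=\frac{V(x_j)}n,\qquad\phi_j(x)=N\phi\big(N(x-x_j)\big).
\]
On $\T$ the index $j$ is taken modulo $n$. We keep only the indices with $|V(x_j)|\ge1/n$. There are $O(n)$ of them. Define
\begin{equation}\label{Wn}
V_n=\sum_ja_j\phi_j,\qquad W_n=\sum_j\frac{a_j}{1+a_j\ell}\,\phi_j .
\end{equation}
Since $|a_j|\ell\ge n\ge2$, we have $|1+a_j\ell|\ge1$, and every coefficient of $W_n$ lies in $(0,2/\ell]$. Also $|\hat\phi_j(\xi)|\lesssim(1+|\xi|/N)^{-1}$, so $\|\phi_j\|_{H^{-1/2}}^2\lesssim\ell$. Hence
\begin{equation}\label{small}
\|W_n\|_{L^1}+\|W_n\|_{H^{-1/2}}\lesssim n\ell^{-1/2}\to0 .
\end{equation}
Nevertheless, the Lax operator sees $W_n$ as if it were $V$.

\begin{proposition}\label{hom}
Let $z,V\in\CC$ and $y=z+V$. Let $z_n\in\CC$ be supported in a fixed compact set and converge uniformly to $z$. Put $u_n=z_n+W_n$. For every sufficiently large $\kappa$ the following hold.
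\begin{enumerate}
\item The operators $1-y\G$ and, for large $n$, $1-u_n\G$ are invertible on $L^2$. Moreover, $\TT(u_n)\to\TT(y)$ in the norm of operators from $H^1$ to $H^{-1}$.
\item $(L_{u_n}+\kappa)^{-1}\to(L_y+\kappa)^{-1}$ in the norm of operators on $L^2_+$.
\item If $V\ge0$, then $L_{u_n}+\kappa\ge1$ for large $n$.
\end{enumerate}
\end{proposition}

We have $\G f(x)=\int G(x-x')f(x')\,dm(x')$, where $G(x)=\int_{\xi\ge0}e^{i\xi x}(\xi+\kappa)^{-1}d\xi$. This kernel is continuous away from $0$ and satisfies
\[
G(-x)=\overline{G(x)},\qquad\|G\|_{L^2}^2\le2/\kappa,\qquad G(x)=\log(1/|x|)+O(1)\ \text{ as }x\to0 .
\]
We take $\kappa$ so large that
\begin{equation}\label{kappa}
\|G\|_{L^2}\|V\|_{L^2}\le\tfrac14,\qquad\|V\|_{L^\infty}+\sup_n\|z_n\|_{L^\infty}\le\tfrac\kappa4 .
\end{equation}
In this section, implicit constants may depend on $V$ and $\kappa$.

Let $I_j=\{|x-x_j|<1/N\}$, $\Omega=\bigcup I_j$, and $\mathcal H=L^2(\Omega,|V_n|\,dm)$. Define $a=a_j$ and $Ph=\int h\phi_j\,dm$ on $I_j$. Thus $P$ is the orthogonal projection of $\mathcal H$ onto the functions that are constant on each $I_j$. For $x,x'\in\Omega$, put
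\[
K(x,x')=\begin{cases}G(x-x')-\ell&\text{if $x,x'$ lie in the same $I_j$,}\\ G(x-x')&\text{otherwise,}\end{cases}
\]
and let $\K h(x)=\int K(x,x')h(x')V_n(x')\,dm(x')$. Then
\begin{equation}\label{split}
\G(V_nh)=a\ell Ph+\K h\quad\text{on }\Omega .
\end{equation}

\begin{lemma}\label{riemann}
For large $n$ we have $\|\K\|_{\mathcal H\to\mathcal H}\le\frac12$. Moreover, uniformly for $\|\psi\|_{H^1}\le1$,
\[
\sup_\Omega|P\psi-\psi|+\sup_\Omega|\K P\psi-\G(V\psi)|+\|V_nP\psi-V\psi\|_{H^{-1}}\to0 .
\]
\end{lemma}

\begin{proof}
By Riemann sums, $[FV_n]\to[FV]$ and $[F|V_n|]\to[F|V|]$, uniformly for $F$ in any bounded equicontinuous family. The discarded indices contribute $O(1/n)$. The unit ball of $H^1$ is such a family, so the first and third terms tend to zero.

For small $\delta>0$, let $G_\delta$ be the product of $G$ with a continuous $[0,1]$-valued cutoff that vanishes for $|x|\le\delta$ and equals $1$ for $|x|\ge2\delta$. If $x,x'\in I_j$, then $|K(x,x')|\le|\log(N|x-x'|)|+O(1)$. The integral of this against $\phi_j(x')$ is $O(1)$. Hence, for $x\in\Omega$ and large $n$,
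\[
\int|K(x,x')-G_\delta(x-x')|\,|V_n(x')|\,dm(x')\lesssim\frac1n+\frac1n\sum_{1\le i\le n\delta}\log\frac ni\lesssim\frac1n+\delta\log\frac1\delta .
\]
Also $\int|G-G_\delta|(x-x')|V(x')|\,dm(x')\lesssim\delta\log\frac1\delta$. We apply the Riemann sum limits to $G_\delta(x-\cdot)\psi$ and to $|G_\delta(x-\cdot)|$, and then let $\delta\to0$. This shows that the second term tends to zero, and that
\[
\limsup_n\,\sup_{x\in\Omega}\int|K(x,x')|\,|V_n(x')|\,dm(x')\le\|G\|_{L^2}\|V\|_{L^2}\le\tfrac14 .
\]
Since $|K|$ is symmetric, Schur's test gives the bound on $\K$.
\end{proof}

\subsection{Proof of Proposition \ref{hom}}
We first treat $W_n$ alone. Let $F\in H^1$, and suppose that $\rho\in L^2$ solves $(1-W_n\G)\rho=W_nF$. Then $\rho=V_nh$, where $h=(F+\G\rho)/(1+a\ell)$ is bounded on $\Omega$. By \eqref{split},
\begin{equation}\label{reduced}
(\Lambda-\K)h=F\quad\text{in }\mathcal H,\qquad\text{where}\quad\Lambda=1+a\ell(1-P).
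\end{equation}
The operator $\Lambda$ is self-adjoint, with eigenvalues $1$ and $1+a_j\ell$. Hence $\|\Lambda^{-1}\|\le1$, and $\|(\Lambda-\K)^{-1}\|\le2$ for large $n$. The case $F=0$ shows that $1-W_n\G$ is injective. Since $W_n\G$ is compact, $1-W_n\G$ is invertible, and $\TT(W_n)F=V_nh$.

Now let $\|F\|_{H^1}\le1$ and $\psi=(1-\G V)^{-1}F$. Then $\TT(V)F=V\psi$, and $\|\psi\|_{H^1}\lesssim1$ by \eqref{kappa}. Since $\Lambda P=P$ and $F=\psi-\G(V\psi)$,
\[
(\Lambda-\K)(P\psi-h)=(P\psi-\psi)+\big(\G(V\psi)-\K P\psi\big).
\]
As $\|V_n\|_{L^1}\lesssim1$, Lemma \ref{riemann} yields $\|h-P\psi\|_{\mathcal H}\to0$. Hence $\|V_n(h-P\psi)\|_{L^1}\to0$. Using $L^1\subset H^{-1}$ and the lemma again, we obtain $V_nh\to V\psi$ in $H^{-1}$, uniformly in $F$. Thus $\TT(W_n)\to\TT(V)$ in norm from $H^1$ to $H^{-1}$. By \eqref{TR}, $\RR(W_n)\to\RR(V)$ in norm on $L^2$.

Next we add $z_n$. By \eqref{kappa}, $\|z\RR(V)\|\le\frac13$. So $1-z_n\RR(W_n)$ is invertible for large $n$, and its inverse converges in norm on $L^2$. We use the identities
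\begin{gather*}
1-(z+W)\G=\big(1-z\RR(W)\big)(1-W\G),\\
\TT(z+W)=\TT(W)+\big(1+\TT(W)\G\big)\big(1-z\RR(W)\big)^{-1}z\big(1+\G\TT(W)\big).
\end{gather*}
The second follows from the first and $z+W=(1-z\RR(W))W+z(1+\G\TT(W))$. We apply them to the pairs $(z_n,W_n)$ and $(z,V)$. Read from right to left, the factors of the last product converge in norm along $H^1\to L^2\to L^2\to H^{-1}$. This proves (1), and (2) follows from \eqref{TR}.

Finally, let $V\ge0$. Then $\Lambda\ge1$ and $\K$ is self-adjoint on $\mathcal H$, so $\Lambda-\K\ge0$ for large $n$. Given $f\in H^1_+$, put $h=f/(1+a\ell)$ and $\rho=V_nh=W_nf$. By \eqref{split},
\[
\la\G\rho,\rho\ra=\la(a\ell P+\K)h,h\ra_{\mathcal H}\le\la(1+a\ell)h,h\ra_{\mathcal H}=\la W_nf,f\ra .
\]
Therefore
\[
\la W_nf,f\ra^2=\la\rho,f\ra^2\le\la\G\rho,\rho\ra\la(D+\kappa)f,f\ra\le\la W_nf,f\ra\la(D+\kappa)f,f\ra ,
\]
so $L_{W_n}\ge-\kappa$. Using this for one value of $\kappa$, we see that $L_{u_n}$ is bounded below uniformly in large $n$. This gives (3) for all sufficiently large $\kappa$. \qed

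\section{Limits of solutions on the line}\label{sec:line}

Let $X=\R$, and let $u_n$, $y$, and $\kappa$ be as in Proposition \ref{hom}. Fix $\chi\in\CC$ equal to $1$ on the supports of $y$ and of all the $u_n$. Put $Z=\{(t,\zeta):t\ne0,\ \im\zeta\ge0\}$. We first show that the free resolvent in Theorem \ref{explicit}(2) is a smoothing perturbation of $\G$, even for real $\zeta$.

\begin{lemma}\label{free}
For $p=(t,\zeta)\in Z$ and $\rho\in H^{-1}$, there is a unique $f\in L^2_+$ with
\begin{equation}\label{ode}
(i\partial_\xi-2t\xi-\zeta)\hat f=-2t\,\widehat{\chi\rho}\quad\text{on }(0,\infty).
\end{equation}
Write $f=\G(\chi\rho)+E_p\rho$ and $\Gamma_p\rho=\frac i{2t}\hat f(0^+)$. Then $E_p:H^{-1}\to H^1$ and $\Gamma_p:H^{-1}\to\C$ are bounded. In operator norm, they are smooth functions of $p$ up to the boundary of $Z$.
\end{lemma}

\begin{proof}
Put $\Theta(\xi)=t\xi^2+\zeta\xi$. The homogeneous solution $e^{-i\Theta}$ has modulus at least $1$ on $(0,\infty)$, which gives uniqueness.

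Let $\|\rho\|_{H^{-1}}\le1$ and $g=\widehat{\chi\rho}/(\xi+\kappa)$. Up to constants, the derivatives of $\widehat{\chi\rho}$ are the transforms of $x^j\chi\rho$. Hence every derivative of $g$ is bounded in $L^2\cap L^\infty(0,\infty)$, uniformly in $\rho$. Equation \eqref{ode} reads $(1-Q)\hat f=g$, where
\[
Q=\frac1{2t(\xi+\kappa)}\,(i\partial_\xi+2t\kappa-\zeta).
\]
For any $m\ge4$, it is solved by
\[
\hat f(\xi)=g(\xi)+\sum_{j=1}^{m-1}Q^jg(\xi)-2it\int_\xi^\infty e^{i\Theta(\eta)-i\Theta(\xi)}(\eta+\kappa)\,Q^mg(\eta)\,d\eta .
\]
The first term is the transform of $\G(\chi\rho)$. Each $Q^jg$ is a polynomial in $1/t$ and $\zeta$. Its coefficients are linear in $\rho$, and remain bounded in $L^2\cap L^\infty$ after multiplication by $\la\xi\ra^j$.

In the integral, the exponential has modulus at most $1$. So the integrand is $O(\la\eta\ra^{1-m})$, locally uniformly in $p$. Each derivative in $p$ costs at most a factor $\la\eta\ra^2$. For $m\ge2d+4$, the integral and its first $d$ derivatives in $p$ are therefore $O(\la\xi\ra^{-2})$. Since $f$ does not depend on $m$, the lemma follows.
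\end{proof}

\begin{lemma}\label{fred}
For every $p\in Z$, the operator $1-\TT(y)E_p$ is invertible on $H^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{TR}, $\TT(y)$ maps $L^2$ to $L^2$ functions supported in the support of $y$. So $\TT(y)E_p$ is compact on $H^{-1}$, and it suffices to prove injectivity.

Suppose that $\rho=\TT(y)E_p\rho$. Then $\rho\in L^2$ and $\rho=yf$, where $f=\G\rho+E_p\rho\in H^1_+$. In particular $\chi\rho=\rho$, and \eqref{ode} becomes
\[
i\partial_\xi\hat f=(2t\xi+\zeta)\hat f-2t\,\widehat{yf}\quad\text{on }(0,\infty).
\]
Thus $\hat f\in H^1(0,\infty)$. Pairing with $\hat f$ and taking imaginary parts gives
\[
-\tfrac12|\hat f(0^+)|^2=\im\zeta\,\|f\|_{L^2}^2 .
\]
If $\im\zeta>0$, then $f=0$. If $\zeta$ is real, then $\hat f(0^+)=0$. In that case $xf\in L^2_+$, and the equation says that $(x-\zeta)f=2tL_yf$. Hence
\[
0=\im\la(x-\zeta)f,L_yf\ra=\im\la(x-\zeta)f,Df\ra=\re\int(x-\zeta)f\,\overline{f'}\,dm=-\tfrac12\|f\|_{L^2}^2 .
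\]
In both cases $f=0$, and so $\rho=0$.
\end{proof}

\begin{proposition}\label{linelimit}
We have $\Phi_tu_n\to\Phi_ty$ uniformly, with all derivatives in $(t,x)$, on compact subsets of $\{t\ne0\}$. If $V\ge0$, then also $\Phi_tu_n\rightharpoonup\Phi_ty$ weakly in $H^{-1}$ for each $t\ne0$.
\end{proposition}

\begin{proof}
Let $u$ be $y$ or $u_n$, and let $\im\zeta>0$. Take $f$ from Theorem \ref{explicit}(2) with $u_0=u$, and put $\rho=u(1+f)$. Then $\chi\rho=\rho$, so $f=\G\rho+E_p\rho$ by Lemma \ref{free}. Hence $(1-u\G)\rho=u(\chi+E_p\rho)$, that is,
\[
(1-\TT(u)E_p)\rho=\TT(u)\chi .
\]

Fix $C>1$ and restrict $p$ to the compact set where $C^{-1}\le|t|\le C$, $|\re\zeta|\le C$, and $0\le\im\zeta\le1$. By Proposition \ref{hom}(1) and Lemmas \ref{free} and \ref{fred}, the operator $1-\TT(u_n)E_p$ is invertible there for large $n$. Its inverse converges to $(1-\TT(y)E_p)^{-1}$, uniformly with all derivatives in $p$. For $\im\zeta>0$ we have
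\[
(\Pi\Phi_tu)(\zeta)=\Gamma_p\big(1-\TT(u)E_p\big)^{-1}\TT(u)\chi .
\]
Both sides are continuous up to $\im\zeta=0$, so the identity holds there too. Since $\Phi_tu=2\re\Pi\Phi_tu$, the first claim follows.

If $V\ge0$, then $L_{u_n}+\kappa\ge1$ for large $n$. By \eqref{TR},
\[
\la(L_{u_n}+\kappa)^{-1}\Pi u_n,\Pi u_n\ra=\la\TT(u_n)\chi,\chi\ra-[u_n],
\]
which is bounded. By Lemma \ref{apriori}, $\Phi_tu_n$ is bounded in $H^{-1}$. The first claim identifies its weak limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line}]
Suppose first that $z\in\CC_0$ and $y\in\CC$. Take $V=y-z$ and $z_n=z-[W_n]\phi$, so that
\begin{equation}\label{un}
u_n=z+W_n-[W_n]\phi\in\CC_0 .
\end{equation}
The functions $u_n-z$ have integral zero and lie in a fixed compact set. Hence their Fourier transforms are $O(|\xi|\|W_n\|_{L^1})$. Together with \eqref{small}, this gives $u_n\to z$ in $\dot H^{-1/2}$. Proposition \ref{linelimit} gives the convergence of the solutions.

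In general, approximate $z$ in $\dot H^{-1/2}$ by elements of $\CC_0$, and $y$ in $H^\infty$ by elements of $\CC$. By continuity of the flow and the equation, the solutions with the approximating data converge to $\Phi_ty$ locally uniformly with all derivatives. A diagonal argument finishes the proof.
\end{proof}

\section{Limits of solutions on the circle}\label{sec:circle}

Let $X=\T$ and fix $T\ne0$. For $k\ge1$ and $b\in\R$, put
\[
\theta_k(b)=\begin{cases}e^{iTk^2-2iTkb}&\text{if }Tk\in\pi\Z,\\0&\text{otherwise.}\end{cases}
\]

\subsection{One step}
We compute the effect at time $T$ of replacing a small bump $V$ by the corresponding spikes. It is essential that the constant below does not depend on the background $y$.

\begin{proposition}\label{step}
Let $V\in\CC$ be nonnegative and supported in $[x_*-\delta,x_*+\delta]$, and put $c=[V]$. Let $Y$ be a compact subset of $\CC$ in the $C^\infty$ topology. Then
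\[
\lim_n\,\sup_{y\in Y}|\lambda_0(y-V+W_n)-\lambda_0(y)|=0,
\]
and for each $k\ge1$,
\[
\limsup_n\,\sup_{y\in Y}\Big|\big(\Phi_T(y-V+W_n)-\Phi_Ty\big)^\wedge(k)+\theta_k([y])\hat V(k)\Big|\le C_k\,c\,(c+\delta).
\]
The constant $C_k$ depends only on $k$ and $T$.
\end{proposition}

\begin{proof}
The quantities $\lambda_0(y)$, $\Phi_Ty$, and $[y]$ are continuous in $y$. By compactness, it suffices to take $y_n\to y$ in $C^\infty$ and to compare $u_n=y_n-V+W_n$ with $y$. By Proposition \ref{hom}, for suitable $\kappa$ and all large $n$,
\[
A_n:=L_{u_n}+\kappa\ge1,\qquad A:=L_y+\kappa\ge1,\qquad\|A_n^{-1}-A^{-1}\|\to0 .
\]
Consequently $A_n^{-1/2}\to A^{-1/2}$ in norm, and $e^{i\tau A_n}\to e^{i\tau A}$ strongly for each $\tau\in\R$. Each eigenvalue converges, and each eigenprojection converges in norm. This proves the first claim. Note also that $[u_n]\to[y]-c$.

\smallskip
\emph{Step 1: isolating the defect.} Define
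\[
\Sigma=A^{1/2}SA^{-1/2},\qquad U=e^{-iT(1+2L_y)},\qquad\psi=A^{1/2}1,
\]
and define $\Sigma_n$, $U_n$, $\psi_n$ in the same way from $u_n$. The identity $S^*AS=A+1$ gives
\begin{equation}\label{iso}
\Sigma^*\Sigma=1+A^{-1},\qquad\Sigma^*A^{-1/2}=A^{-1/2}S^*,
\end{equation}
and likewise for each $n$. In particular $\|\Sigma_n\|\le\sqrt2$. The second identity and the density of the range of $A^{-1/2}$ show that $\Sigma_n^*\to\Sigma^*$ strongly. Then $\Sigma_n\to\Sigma$ weakly, and the first identity upgrades this to strong convergence.

We have $\|\psi_n\|^2=\kappa-[u_n]\to\|\psi\|^2+c$ and $A_n^{-1/2}\psi_n=1$. So $\psi_n\rightharpoonup\psi$, and $h_n=\psi_n-\psi$ satisfies
\[
h_n\rightharpoonup0,\qquad\|h_n\|^2\to c .
\]
Since $\Pi y=\kappa-A1$ and $S^*1=0$, Theorem \ref{explicit}(1) reads
\[
\overline{\widehat{\Phi_Ty}(k)}=-\la(\Sigma U)^k\psi,\psi\ra,\qquad k\ge1,
\]
and likewise for $u_n$. The operators $(\Sigma_nU_n)^k$ and their adjoints converge strongly. So the cross terms between $\psi$ and $h_n$ vanish in the limit, and
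\begin{equation}\label{defect}
\overline{\widehat{\Phi_Tu_n}(k)}=\overline{\widehat{\Phi_Ty}(k)}-\la(\Sigma_nU_n)^kh_n,h_n\ra+o(1).
\end{equation}
The same argument applies at time $0$, where $\hat u_n(k)\to\hat y(k)-\hat V(k)$. It gives
\begin{equation}\label{time0}
\la\Sigma_n^kh_n,h_n\ra\to\overline{\hat V(k)}=\int e^{ikx}V\,dm .
\end{equation}

\smallskip
\emph{Step 2: an approximate commutation relation.} Call a sequence $g_n\in L^2_+$ \emph{null} if $g_n\rightharpoonup0$, and write $\|g_n\|_*=\limsup_n\|g_n\|$. The operators $\Sigma_n$ and $e^{i\tau A_n}$ preserve null sequences, because their adjoints converge strongly. Since $A^{-1}$ is compact, \eqref{iso} gives
\begin{equation}\label{isom}
\la\Sigma_ng_n,\Sigma_ng_n'\ra=\la g_n,g_n'\ra+o(1)
\end{equation}
for null sequences $g_n$ and $g_n'$. We claim that also
\begin{equation}\label{weyl}
\big\|(U_n\Sigma_n-e^{-2iT}\Sigma_nU_n)g_n\big\|_*\le2|T|c\,\|g_n\|_* .
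\end{equation}

Indeed, $S^*AS=A+1$ and $SS^*=1-\la\cdot,1\ra1$ give $ASf-S(A+1)f=\la ASf,1\ra1$ for $f\in H^1_+$. Take $f=A^{-1/2}g$ with $g\in H^1_+$, and apply $A^{1/2}$. This shows that $\Sigma g\in H^1_+$ and
\[
A\Sigma g-\Sigma(A+1)g=\la\Sigma g,\psi\ra\psi .
\]
By Duhamel's formula and density, for every $g\in L^2_+$,
\[
\Sigma e^{-2iT(A+1)}g-e^{-2iTA}\Sigma g=i\int_0^{2T}\la\Sigma e^{-i\tau(A+1)}g,\psi\ra\,e^{-i(2T-\tau)A}\psi\,d\tau .
\]
The same identity holds for each $n$. Let $d_n$ be its left side with $g=g_n$. This is a null sequence, and it differs from the vector in \eqref{weyl} by a unimodular factor. Pairing with $d_n$ gives
\[
\|d_n\|^2\le\Big|\int_0^{2T}\big|\la\Sigma_ne^{-i\tau(A_n+1)}g_n,\psi_n\ra\big|\,\big|\la\psi_n,e^{i(2T-\tau)A_n}d_n\ra\big|\,d\tau\Big| .
\]
For fixed $\tau$, both inner products pair $\psi_n$ with a null sequence. So $\psi_n$ may be replaced by $h_n$, with error $o(1)$. The integrand is uniformly bounded, and by \eqref{isom} its upper limit is at most $c\|g_n\|_*\|d_n\|_*$. Fatou's lemma proves \eqref{weyl}.

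In the rest of the proof, $O_*(\epsilon)$ denotes a sequence whose modulus has upper limit at most $C(k,T)\epsilon$. Applying \eqref{weyl} $k(k-1)/2$ times, we find
\begin{equation}\label{ordered}
\la(\Sigma_nU_n)^kh_n,h_n\ra=e^{-iTk(k-1)}\mu_n+O_*(c^2),\qquad\mu_n:=\la\Sigma_n^kU_n^kh_n,h_n\ra .
\end{equation}

\smallskip
\emph{Step 3: the case $Tk\notin\pi\Z$.} By \eqref{isom} and \eqref{time0},
\[
\|\Sigma_nh_n-e^{ix_*}h_n\|_*^2=\int|e^{ix}-e^{ix_*}|^2V\,dm\le\delta^2c .
\]
Using \eqref{isom}, then \eqref{weyl}, and then this bound, we get
\begin{align*}
\mu_n&=\la\Sigma_n^{k+1}U_n^kh_n,\Sigma_nh_n\ra+o(1)\\
&=e^{2iTk}\la\Sigma_n^kU_n^k\Sigma_nh_n,\Sigma_nh_n\ra+O_*(c^2)=e^{2iTk}\mu_n+O_*(c^2+\delta c).
\end{align*}
Since $e^{2iTk}\ne1$, it follows that $\mu_n=O_*(c^2+\delta c)$. By \eqref{defect} and \eqref{ordered}, this is the desired estimate.

\smallskip
\emph{Step 4: the case $Tk\in\pi\Z$.} Now $U_n^k$ acts on the $j$th eigenfunction of $L_{u_n}$ as multiplication by $e^{-iTk}e^{-2iTk(\lambda_j(u_n)-j)}$. Fix $J$. The projection of $h_n$ onto the eigenfunctions with $j\le J$ tends to zero. For $j>J$, \eqref{eig} gives
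\[
\lambda_J(u_n)-J+[y]\le\lambda_j(u_n)-j+[y]\le[y]-[u_n].
\]
As $n\to\infty$, the right side tends to $c$. The left side tends to $\lambda_J(y)-J+[y]$, which tends to $0$ as $J\to\infty$. Therefore
\[
\big\|U_n^kh_n-e^{-iTk+2iTk[y]}h_n\big\|_*\le2|T|k\,c^{3/2}.
\]
By \eqref{time0} and \eqref{ordered},
\[
\la(\Sigma_nU_n)^kh_n,h_n\ra=\overline{\theta_k([y])\hat V(k)}+O_*(c^2).
\]
Inserting this in \eqref{defect} completes the proof.
\end{proof}

\subsection{Cancelling the defect}
Each step lowers the mean of the datum, and so rotates the phase $\theta_k$ of the next defect. We arrange for this phase to make a whole number of turns.

\begin{proposition}\label{many}
Let $z,v\in\CC_0$, and let $\mathcal E\subset\CC_0$ be compact in the $C^\infty$ topology. There are $z_M\in\CC_0$ such that $z_M\to z$ in $\dot H^{-1/2}$ and
\[
\lim_{M\to\infty}\,\sup_{\eta\in\mathcal E}\|\Phi_T(z_M+\eta)-\Phi_T(v+\eta)\|_{H^{-s}}=0\qquad\text{for every }s>\tfrac12 .
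\]
\end{proposition}

\begin{proof}
Choose $b>0$ such that $q=Tb/\pi$ is an integer and $V=v+b-z\ge0$. Then $[V]=b$. Put $y_0=v+b$. By \eqref{gal},
\begin{equation}\label{start}
\Phi_T(y_0+\eta)=b+\Phi_T(v+\eta).
\end{equation}
Let $\chi_1,\dots,\chi_M$ be a smooth nonnegative partition of unity, subordinate to arcs of length $O(1/M)$. For $\nu=pM+i$ with $0\le p<M$ and $1\le i\le M$, put
\[
V^\nu=\chi_iV/M,\qquad c_\nu=[V^\nu]=O(M^{-2}).
\]

For $\nu=1,\dots,M^2$ we define inductively
\[
y_\nu=y_{\nu-1}-V^\nu+W^\nu ,
\]
where $W^\nu$ is the array \eqref{Wn} built from $V^\nu$. We apply \eqref{small} and Proposition \ref{step} with $Y=y_{\nu-1}+\mathcal E$. Taking $n$ large enough at each step, we obtain, for all $\eta\in\mathcal E$ and $1\le k\le M$,
\begin{gather*}
\|W^\nu\|_{L^1}+\|W^\nu\|_{H^{-1/2}}+|\lambda_0(y_\nu+\eta)-\lambda_0(y_{\nu-1}+\eta)|\le M^{-3},\\
\big(\Phi_T(y_\nu+\eta)-\Phi_T(y_{\nu-1}+\eta)\big)^\wedge(k)=-\theta_k([y_{\nu-1}])\widehat{V^\nu}(k)+O_k(M^{-3}).
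\end{gather*}
Here and below, the constants do not depend on $M$, $\nu$, or $\eta$.

For $\nu=pM+i$ we have $[y_{\nu-1}]=b-bp/M+O(1/M)$. Since $|\widehat{V^\nu}(k)|\le c_\nu$ and $\sum c_\nu=b$,
\[
\sum_\nu\theta_k([y_{\nu-1}])\widehat{V^\nu}(k)=\theta_k(b)\,\hat V(k)\,\frac1M\sum_{p=0}^{M-1}e^{2\pi ikqp/M}+O_k(1/M).
\]
As $q\ne0$, the geometric sum vanishes once $M>k|q|$. Summing over $\nu$ and using \eqref{start}, we find
\begin{equation}\label{modes}
\big(\Phi_T(y_{M^2}+\eta)-\Phi_T(v+\eta)\big)^\wedge(k)=O_k(1/M)
\end{equation}
for each $k\ge1$ and all large $M$.

Now $y_{M^2}=z+\sum_\nu W^\nu$ has mean $O(1/M)$. Put $z_M=y_{M^2}-[y_{M^2}]$. Then $\|z_M-z\|_{\dot H^{-1/2}}=O(1/M)$, and by \eqref{gal} the estimate \eqref{modes} also holds with $z_M$ in place of $y_{M^2}$.

Finally, $\lambda_0(z_M+\eta)=\lambda_0(y_0+\eta)+O(1/M)$ is bounded below. By Lemma \ref{apriori}, $\Phi_T(z_M+\eta)$ is bounded in $H^{-s'}$ for every $s'>\frac12$, uniformly in $M$ and $\eta$. Taking $\frac12<s'<s$, we see that convergence of each Fourier coefficient implies convergence in $H^{-s}$.
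\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}]
We may replace $z$ by a nearby element of $\CC_0$, and $w$ by a partial Fourier sum of high order. So assume $z,w\in\CC_0$, and put $v=\Phi_{-T}w$.

Let $P_0$ be the projection onto the frequencies $1\le|k|\le k_0$, and let $B$ be a closed ball about $0$ in the finite-dimensional space $P_0\CC_0$. For $g\in B$, put $\eta(g)=\Phi_{-T}(w+g)-v$. Choose $B$ so small that $\|\eta(g)\|_{\dot H^{-1/2}}$ and $\|g\|_{H^{-s}}$ are less than $\varepsilon/2$ on $B$.

Proposition \ref{many} with $\mathcal E=\eta(B)$ shows that $\Phi_T(z_M+\eta(g))\to w+g$ in $H^{-s}$, uniformly on $B$. For large $M$, the continuous map
\[
g\mapsto g-P_0\big(\Phi_T(z_M+\eta(g))-w\big)
\]
therefore sends $B$ into itself. By Brouwer's theorem it has a fixed point $g$. For $M$ large, $u_0=z_M+\eta(g)$ has all the required properties.
\end{proof}

\section{Symplectic non-squeezing for the Benjamin--Ono flow}\label{sec:sns}

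On the line, a general functional $l$ is not controlled by local convergence. We use instead the weak convergence in Proposition \ref{linelimit}, which requires $y\ge z$. The next lemma allows us to meet this condition by adding a broad plateau. Fix $\chi\in\CC$ with $0\le\chi\le1$ and $\chi=1$ near $0$, and put $\chi_L=\chi(\cdot/L)$.

\begin{lemma}\label{plateau}
Let $X=\R$, $v\in\CC$, and $b\in\R$. Then
\[
\lim_{L\to\infty}\big\|\Phi_T(v+b\chi_L)-b\chi_L-(\Phi_Tv)(\cdot-2bT)\big\|_{L^2}=0 .
\]
\end{lemma}

\begin{proof}
Put $\tilde v(t)=(\Phi_tv)(\cdot-2bt)$ and $\tilde u=b\chi_L+\tilde v$. Then
\[
F:=\partial_t\tilde u-\partial_x(|D|\tilde u-\tilde u^2)=\partial_x\big(-b|D|\chi_L+b^2\chi_L^2+2b(\chi_L-1)\tilde v\big).
\]
As $L\to\infty$, this tends to $0$ in $L^2$ uniformly for $|t|\le|T|$, while $\|\partial_x\tilde u\|_{L^\infty}$ stays bounded. The difference $d=\Phi_t(v+b\chi_L)-\tilde u$ vanishes at $t=0$. Integration by parts gives
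\[
\tfrac12\tfrac d{dt}\|d\|_{L^2}^2=-\la d\,\partial_x\tilde u,d\ra-\la F,d\ra .
\]
The lemma follows from Gr\"onwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sns}]
After decreasing $R$, we may assume that $z\in\CC_0$. Let $B_R$ be the set of $u_0\in\CC_0$ with $\|u_0-z\|_{\dot H^{-1/2}}<R$. If the theorem fails, then $\la l,\Phi_Tu_0\ra$ is bounded on $B_R$.

We first regularize $l$. Choose $a_0>0$ so that $\|z(\cdot-a)-z\|_{\dot H^{-1/2}}<R/2$ for $|a|\le a_0$. Translation by such an $a$ maps $B_{R/2}$ into $B_R$ and commutes with $\Phi_T$. Take a real $\varrho\in C_c^\infty((-a_0,a_0))$ with integral zero, and define $\tilde l$ by
\[
\widehat{\tilde l}(\xi)=\hat l(\xi)\int\varrho(a)e^{ia\xi}\,da .
\]
We can choose $\varrho$ so that $\tilde l\ne0$. The multiplier is a Schwartz function vanishing at $0$, so $\tilde l\in H^\infty$. Since $\la\tilde l,w\ra=\int\varrho(a)\la l,w(\cdot-a)\ra\,da$, there is a constant $C$ such that
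\begin{equation}\label{bounded}
|\la\tilde l,\Phi_Tu_0\ra|\le C\qquad\text{for all }u_0\in B_{R/2}.
\end{equation}

On $\T$, Theorem \ref{circle} with $s=1$ now gives $|\la\tilde l,w\ra|\le C$ for all $w\in\CC_0$. Since $\tilde l$ is nonzero and has mean zero, this is a contradiction.

On $\R$, let $y\in\CC$ satisfy $y\ge z$. The functions $u_n$ in \eqref{un} lie in $B_{R/2}$ for large $n$. By Proposition \ref{linelimit}, $\Phi_Tu_n\rightharpoonup\Phi_Ty$ weakly in $H^{-1}$. Hence \eqref{bounded} gives
\[
|\la\tilde l,\Phi_Ty\ra|\le C\qquad\text{for all }y\in\CC\text{ with }y\ge z .
\]
Given $v\in\CC$, take $b=\|v\|_{L^\infty}+\|z\|_{L^\infty}$. For large $L$, the last bound applies both to $y=v(\cdot+2bT)+b\chi_L$ and to $y=b\chi_L$. We subtract the two, and apply Lemma \ref{plateau} to $v(\cdot+2bT)$ and to $0$. Letting $L\to\infty$ yields
\[
|\la\tilde l,\Phi_Tv\ra|\le2C\qquad\text{for all }v\in\CC .
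\]
Since $\Phi_T$ is a homeomorphism of $H^\infty$, the set $\Phi_T\CC$ is dense among real functions in $L^2$. Thus $\tilde l=0$, which is again a contradiction.
\end{proof}

\section{Sharpness of the results}\label{sec:sharp}

Theorems \ref{line} and \ref{circle} show that the flow is discontinuous everywhere in the critical space, at every fixed time.

\begin{corollary}
Let $X=\R$ or $\T$, $T\ne0$, and $z\in\dot H^{-1/2}(X)$. Then $\Phi_Tu_0$ has no limit in the sense of distributions as $u_0\in\CC_0$ tends to $z$ in $\dot H^{-1/2}$.
\end{corollary}

By \cite{GKT,KLV}, both theorems become false if the distance between the data is measured in $H^s$ with $s>-\frac12$. On the circle we can locate the transition on a logarithmic scale. For a continuous weight $\gamma:[0,\infty)\to[1,\infty)$, put
\[
\|f\|_\gamma^2=\int\la\xi\ra^{-1}\gamma(|\xi|)\,|\hat f(\xi)|^2\,d\xi .
\]
For $\gamma(\xi)=\log(3+\xi)$ this is the norm of $H^{-1/2,\sqrt{\log}}$, in which \eqref{BO} is well-posed on $\T$ \cite{GT}.

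\begin{corollary}
Suppose that $\gamma(\xi)=o(\log\xi)$ as $\xi\to\infty$, and let $z\in\CC_0$. Then Theorems \ref{line} and \ref{circle} remain true when the distance from the initial data to $z$ is measured in the norm $\|\cdot\|_{\dot H^{-1/2}}+\|\cdot\|_{L^1}+\|\cdot\|_\gamma$.
\end{corollary}

\begin{proof}
The bound $|\hat\phi_j(\xi)|\lesssim(1+|\xi|/N)^{-1}$ gives $\|\phi_j\|_\gamma=o(\ell)$ as $\ell=\log N\to\infty$. Hence $\|W_n\|_\gamma\lesssim n\ell^{-1}\max_j\|\phi_j\|_\gamma$. The only constraint on $\ell_n$ was $\ell_n\ge n^3$, so we may choose it such that $\|W_n\|_\gamma\to0$. By \eqref{small}, also $\|W_n\|_{L^1}\to0$. In the proof of Proposition \ref{many}, we require in addition that $\|W^\nu\|_\gamma\le M^{-3}$. All other corrections to the data are small in $C_c^\infty$, so the proofs go through unchanged.
\end{proof}

\end{document}
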